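\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\one{\mathbf 1}
\def\Bl{\mathsf B}
\def\Rd{\mathsf R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Competitive Erosion in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In competitive erosion, red and blue random walkers take turns capturing each other's territory. We prove that on the cylinder of side $n$ in dimension $d\ge3$, the largest deviation of the stationary interface from a hyperplane is of exact order $\sqrt{\log n}$.
\end{abstract}

Let $\T=(\Z/n\Z)^{d-1}$ and $N=n^{d-1}$. Let $V$ be the product of $\T$ with a path on $n+1$ vertices, with a loop at each site of the top and bottom levels, so that $V$ is $2d$-regular. We write sites as $y=(x,z)$ and call $z$ the height. {\bf Competitive erosion} is a Markov chain $S_t$ on the $k$-element subsets of $V$. Sites in $S_t$ are blue and the others are red. A blue particle starts at a uniform site of the bottom level and performs simple random walk until it reaches a red site $X_t$; we set $S_{t+1/2}=S_t\cup\{X_t\}$. A red particle then starts at a uniform site of the top level and walks until it reaches a blue site $Y_t$; we set $S_{t+1}=S_{t+1/2}\setminus\{Y_t\}$.

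Number the levels so that $0\le k-\#\{z\le0\}<N$. A set $S$ is {\bf $m$-flat} if
\[ \{z\le -m\}\subset S\subset\{z\le m\}. \]

\begin{theorem}\label{main}
Fix $d\ge3$, $\alpha\in(0,\frac12)$ and $\gamma>0$. There are constants $0<a<b<\infty$ such that, for all large $n$, all $k\in[\alpha|V|,(1-\alpha)|V|]$ and every stationary distribution, each of the following events has probability at least $1-n^{-\gamma}$.
\begin{itemize}
\item[\em (i)] The blue set is $b\sqrt{\log n}$-flat.
\item[\em (ii)] There is a blue site above height $a\sqrt{\log n}$ and a red site below height $-a\sqrt{\log n}$.
\end{itemize}
\end{theorem}

A union bound gives a statement that is uniform in time.

\begin{corollary}
For the stationary chain and any fixed $\gamma$, with probability tending to one the smallest $m$ for which $S_t$ is $m$-flat stays between two positive constant multiples of $\sqrt{\log n}$ for all $t\le n^\gamma$.
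\end{corollary}

Ganguly and Peres \cite[Section 2]{GP} list the order of the fluctuations, and the extension to higher dimensions, as open problems. Theorem~\ref{main} settles the first for cylinders of every dimension $d\ge3$. We do not treat other domains, leading constants or the scaling limit.

Our starting point is the method of Jerison, Levine and Sheffield \cite{JLS1,JLS2} for internal diffusion limited aggregation (internal DLA). One sums a discrete harmonic function with a pole over the cluster to get a martingale. A bound on the fluctuations controls this martingale, the martingale gives a better bound, and one iterates. With two colors the sum is no longer a martingale. We obtain a supermartingale from a Poisson kernel whose pole approaches the interface as time passes, but it carries an error of constant size on each dyadic scale. Summed over all scales, this error is of order $\log n$.

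To reach $\sqrt{\log n}$ we must bypass nearly all of the scales. If the color of one site is changed, the resulting discrepancy travels along the path of a simple random walk. Further harmonic martingales show that it cannot stall, and that it is soon annihilated if discrepancies of the opposite sign are in excess. Transience then bounds the influence of each particle on the distant future. We deduce that averages of the interface over boxes of polylogarithmic side are bounded by a constant, which leaves only $O(\log\log n)$ scales for the supermartingale.

Section~\ref{s:main} derives Theorem~\ref{main} from four main lemmas. Section~\ref{s:walk} contains the random walk estimates, and Section~\ref{s:coupling} studies discrepancies. The main lemmas are proved in Section~\ref{s:proofs}.

\subsection*{A brief history of competitive erosion}
The model is due to Propp. For $d=2$, Ganguly, Levine, Peres and Propp \cite{GLPP} proved that the stationary state is $\epsilon n$-flat with probability $1-e^{-c(\epsilon)n}$. They use the sum of the heights as a Lyapunov function. Lemma~\ref{hit}(a) below is an electrical estimate of the same kind as theirs, and the order-preserving coupling is implicit in their diffusive sorting. Ganguly and Peres \cite{GP} located the interface in smooth planar domains, again up to $o(n)$. Fluctuations on the planar cylinder were the subject of a talk by Nicoletti \cite{Nic}, and Ganguly, Levine and Sarkar \cite{GLS} analyzed a version on $\Z$ with a common source. We know of no published fluctuation bound for $d\ge3$.

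For internal DLA in $\Z^d$, $d\ge3$, the upper bound $\sqrt{\log r}$ is due to Jerison, Levine and Sheffield \cite{JLS2} and to Asselah and Gaudilli\`ere \cite{AG1}, and the lower bound to Asselah and Gaudilli\`ere \cite{AG2}. See \cite{BSY} for recent work on cylinders. Lemma~\ref{screen}(b) adapts the thin tentacle and shell crossing estimates of \cite{JLS1,AG1,AG2}, and our lower bound builds a straight tentacle in the spirit of \cite{AG2}. We also borrow second class particles from the theory of exclusion processes, sprinkling from percolation, the Efron--Stein variance bound, and the $H^{-1}$ energy used for Stefan problems.

\section{Proof of Theorem \ref{main}}\label{s:main}

Write $L=\log n$ and assume that $n$ is large. The letters $c,C$ denote positive constants that may depend on $d,\alpha,\gamma$ and on constants fixed earlier. An event is {\bf likely} if it fails with probability at most $n^{-\gamma}$. As $\gamma$ is arbitrary, we may intersect polynomially many likely events at the price of changing constants. A property holds {\bf on} a time interval if it holds at all times in $\frac12\Z$ in that interval. Unless stated otherwise, the chain is stationary.

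The height function of a set $S$ is
\[ h(x)=\#\{z\ge1:(x,z)\in S\}-\#\{z\le0:(x,z)\notin S\}, \]
and $\bar h$ is its mean over $\T$. Exchanging the colors, replacing $z$ by $1-z$ and shifting time by $\frac12$ gives another stationary competitive erosion chain. This {\bf symmetry} changes $h$ to $-h$ and preserves $m$-flatness for integer $m$. Our proofs use the numbering of the levels only through $|\bar h|\le1$, which the symmetry also preserves.

For an integer $j\ge0$, let $P_j(x)$ be the probability that simple random walk on $\T\times\Z$ from $(x,j)$ first hits level $0$ at the origin. Interpolate linearly in $j$ to define $P_\rho$ for real $\rho\ge0$. We call $S$ {\bf $(\rho,b)$-balanced} if
\[ \Big|\sum_{x\in\T}P_\rho(x-x_0)h(x)\Big|\le b\qquad\text{for all }x_0\in\T. \]

\begin{lemma}\label{macro}
{\em (Macroscopic scale)} For each small $\delta>0$ there is a $C$ such that it is likely that $S_0$ is $\delta n$-flat and $(R,CL)$-balanced for all $R\in[\delta n,n]$.
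\end{lemma}

\begin{lemma}\label{descend}
{\em (Balance passes to smaller scales)} There are an integer $K$ and constants $\delta,C_0>0$ with the following property. Let $m,R$ be integers with $m\ge C_0\max(\sqrt L,\log R)$, $Km\le R\le\delta n$ and $R-Km$ even. Put $\tau=N(R-Km)/2$. Then with probability at most $n^{-\gamma}$ the chain is $m$-flat on $[0,\tau]$, $S_0$ is $(R,m/20)$-balanced, and $S_\tau$ is not $(Km,m/10)$-balanced.
\end{lemma}

\begin{lemma}\label{holes}
{\em (Holes rule out early points)} Let $K,\delta$ be as above and $T=n^{4d}$. There is a $C_1$ such that for every integer $m\in[C_1\sqrt L,\delta n/K]$, with probability at most $n^{-\gamma}$ the chain is $m$-flat and $(Km,m/8)$-balanced on $[0,T]$ and $S_T\not\subset\{z\le m/2-1\}$.
\end{lemma}

\begin{lemma}\label{polylog}
{\em (Polylogarithmic scale)} It is likely that $S_0$ is $(R,8)$-balanced for all $R\in[L^{14},n]$.
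\end{lemma}

\begin{proof}[Proof of part {\em (i)}]
Let $m_0=\lfloor\delta n/2K\rfloor$ and $m_{j+1}=\lceil m_j/2\rceil$. Let $\mathcal F_j$ be the event that the chain is $m_j$-flat on $[3jT,n^{5d}]$. By Lemma~\ref{macro}, applied with $\delta/4K$, the event $\mathcal F_0$ is likely. Half a step changes one site and enlarges the flatness bound by at most one. So Lemma~\ref{descend}, Lemma~\ref{holes} and the symmetric form of Lemma~\ref{holes} show that $\mathcal F_j\setminus\mathcal F_{j+1}$ has probability at most $n^{-\gamma}$, provided that $m_j\ge C\sqrt L$ and that there is a scale $R$, admissible in Lemma~\ref{descend}, for which $(R,m_j/20)$-balance is likely.

First take $R\in[\delta n/2,\delta n]$ of the right parity. By Lemma~\ref{macro} this works as long as $m_j\ge CL$. After at most $\log_2n$ iterations we find that
\begin{equation}\label{apriori}
\text{it is likely that $S_0$ is $CL$-flat.}
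\end{equation}
The proof of Lemma~\ref{polylog} uses \eqref{apriori}, and those of Lemmas~\ref{macro}--\ref{holes} do not. We now continue the iteration with $R\in[L^{14},L^{14}+3]$. Since $\log R=O(\log L)$, Lemma~\ref{polylog} allows us to go on as long as $m_j\ge C\sqrt L$.
\end{proof}

\begin{proof}[Proof of part {\em (ii)}]
By symmetry it suffices to find the blue site. Let $m=\lceil b\sqrt L\rceil+1$, $j=\lceil a\sqrt L\rceil<m$ and $\tau=\lfloor N/m^3\rfloor$. By (i) we may assume that the chain is $m$-flat on $[0,\tau]$. If $S_0$ has more than $N$ sites above height $j$, one of them survives until time $\tau$. Otherwise there are at most $(j+2)N$ red sites of height at most $j$, so at least half of the columns contain at most $2j+4$ of them.

Run the walk of each red particle until it hits level $-m$. Its number of visits to $\{-m<z\le m\}$ has mean at most $Cm^2$ from any starting point, and hence an exponential tail on that scale. So it is likely that the first $\tau$ red walks together visit this slab in at most $N/4$ columns. This leaves $N/4$ \emph{good} columns, which initially have at most $2j+4$ red sites up to height $j$, and which no red particle alters.

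A blue walk is a \emph{shot} at $x$ if it first reaches level $-m$ at $(x,-m)$ and then makes $m+j+1$ upward steps. This has probability $q=(2d)^{-(m+j+1)}/N$. If a good column receives $J=2j+5$ shots, then its site of height $j+1$ is blue at time $\tau$. A given column receives $J$ shots with probability at least $\frac12(\tau q/J)^J\ge e^{-Cjm}\ge N^{-1/2}$ when $a$ is small. The numbers of shots are multinomial, hence negatively associated \cite{JP}, and they are independent of the set of good columns. So all good columns fail with probability at most $(1-N^{-1/2})^{N/4}$.
\end{proof}

\section{Random walk estimates on the cylinder}\label{s:walk}

Let $\Delta f(y)=\sum_{y'\sim y}(f(y')-f(y))$ and $\mathcal E(f)=\sum_e(\nabla_ef)^2$. We write $\ip{\cdot}{\cdot}$ for the inner product of counting measure on $V$ or on $\T$. The two ends of $V$ are at distance at least $\alpha n-2$ from level $0$. In this section and the next, the parameters $m,|a|,w,\rho$ are at most $\alpha n/8$.

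A walk started uniformly on the bottom level first hits each level at a uniform site. Before hitting level $a$ it visits a given site of height $a-j$ on average $2dj/N$ times. Let $p_j$ be the transition kernel of the walk, and let $G$ be the symmetric Green function with mean zero, so that $-\Delta_yG(y,y')=\one_{y=y'}-1/|V|$. By reflection, $V$ is a quotient of a torus with sides comparable to $n$. The standard estimates on such a torus give
\begin{equation}\label{green}
\begin{gathered}
p_j(y,y')\le C(j^{-d/2}+n^{-d}),\\
c(1+|y-y'|)^{2-d}-Cn^{2-d}\le G(y,y')\le C(1+|y-y'|)^{2-d}.
\end{gathered}
\end{equation}
In particular, all effective resistances in $V$ are at most $C$.

We have $\sum_xP_\rho(x)=1$, and $(x,z)\mapsto P_{\rho+z}(x)$ lifts to a positive harmonic function on a half-space of $\Z^d$. The Harnack inequality and the difference estimates \cite[Theorems 6.3.8 and 6.3.9]{LL} therefore apply. They show that for $\rho\ge4$ and $|x-x'|+|\rho-\rho'|\le\rho/2$, the value $P_{\rho'}(x')$ is comparable to $P_\rho(x)$, and its first and second differences in either variable are $O(P_\rho(x)/\rho)$ and $O(P_\rho(x)/\rho^2)$. It follows that $P_\rho\le C\rho^{1-d}$ for $\rho\le2n$. Put $D_\rho=P_\rho-P_{\rho+1}$. For a constant $A$ and all $|s|\le\rho/4$,
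\begin{equation}\label{taylor}
|D_\rho|\le AP_\rho/\rho,\qquad |P_{\rho+s}-P_\rho+sD_\rho|\le C(|s|+s^2)P_\rho/\rho^2.
\end{equation}

The next lemma compares the stopping sites of the particles with the height function. Its constants depend only on $d$ and $\alpha$, and it holds equally for every translate of $P_\rho$. Functions on $\T$ are regarded as functions on $V$ that do not depend on $z$.

\begin{lemma}\label{hit}
Let $S$ be $m$-flat, and let $X$ and $Y$ be the stopping sites of a blue and of a red particle released into $S$.
\begin{itemize}
\item[\em (a)] $\EE z(Y)\ge\bar h$ and $\EE z(X)\le\bar h+1$.
\item[\em (b)] If $\rho\ge8m$, then $\EE P_\rho(X)$ and $\EE P_\rho(Y)$ are at most $C/N$.
\item[\em (c)] Let $\rho\ge8m$, $\sigma=\pm1$, $\psi=AP_\rho/\rho$ and $\varphi_\rho=\sigma P_\rho+z\psi$. With $e_\rho=\rho^{-1}+m^2\rho^{-2}+m/n$,
\[
N\EE\varphi_\rho(Y)\ge\sigma+\ip{\psi+\sigma D_\rho}{h}-Ce_\rho,\qquad
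N\EE\varphi_\rho(X)\le\sigma+\ip{\psi-\sigma D_\rho}{h}+Ce_\rho.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa(y)=N\PP(Y=y)$. For $z(y)\ge-m$, let $s(y)$ be the mean of $z(Y)+m$ for a red particle started at $y$, and let $s=0$ below level $-m$. Then $0\le s\le2m$. The function $(z+m)_+-s$ vanishes on $S$ and has Laplacian $-\one_{\rm top}$ off $S$. It is thus $N/2d$ times the expected number of visits of the red particle before it stops, and its Laplacian on $V$ is $\kappa-\one_{\rm top}$. Hence $\Delta s=\one_{z=-m}-\kappa$. Summing by parts against $U$ and against $sU$, we get for any function $U$
\begin{align}
\ip{\kappa}{U}&=\sum_xU(x,-m)-\ip{s}{\Delta U},\label{I1}\\
\ip{\kappa}{(z+m)U}&=\sum_e\bar U_e(\nabla_es)^2-\tfrac12\ip{s^2}{\Delta U},\label{I2}
\end{align}
where $\bar U_e$ is the mean of $U$ over the endpoints of $e$. The highest blue site of column $x$ lies $j\ge h(x)+m$ levels above level $-m$, and $s=j$ there. If $U\ge0$ on $\{z\ge-m\}$, the Cauchy--Schwarz inequality in each column gives
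\begin{equation}\label{I3}
\sum_e\bar U_e(\nabla_es)^2\ge\sum_x(h(x)+m)\min_{|z|\le m}U(x,z).
\end{equation}
Taking $U=1$ proves (a) for $Y$.

Now take $U=P_{\rho+z}(x)$. On the support of $s$ this function is harmonic except at the top level, where $\Delta U$ has $\ell^1$ norm $O(1/n)$. So \eqref{I1} gives $\ip{\kappa}{P_{\rho+z}}=1+O(m/n)$. By the Harnack inequality this proves (b) for $Y$. By \eqref{taylor} it also gives $\ip{\kappa}{P_\rho}=1+\ip{\kappa}{zD_\rho}+O(e_\rho)$. With $\zeta=\psi+\sigma D_\rho$ we conclude that
\[ \ip{\kappa}{\varphi_\rho}=\sigma+\ip{\kappa}{z\zeta}+O(e_\rho). \]
Finally take $U=(A/\rho)P_{\rho+z+m}+\sigma D_{\rho+z+m}$. This is nonnegative for $z\ge-m$ by \eqref{taylor}, equals $\zeta$ on level $-m$, and is $\zeta+O(mP_\rho/\rho^2)$ for $|z|\le m$. On the support of $s$ its Laplacian lives on the top level and has $\ell^1$ norm $O(1/\rho n)$. Subtracting $m$ times \eqref{I1} from \eqref{I2}, and using \eqref{I3} and (b), we obtain
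\[ \ip{\kappa}{z\zeta}\ge\ip{\zeta}{h+m}-m\ip{\zeta}{1}-Cm^2/\rho^2=\ip{\zeta}{h}-Cm^2/\rho^2. \]
This proves (c) for $Y$.

The statements for $X$ follow by symmetry. For (c), write $\varphi_\rho=\psi-(-\sigma P_\rho+(1-z)\psi)$, and note that $N\EE\psi(X)\le C/\rho$ by (b).
\end{proof}

We call $S$ {\bf $(a,p)$-screened} if, for every $x$, a blue particle has probability at most $p/N$ of first reaching level $a$ at $(x,a)$ without having met a red site earlier.

\begin{lemma}\label{screen}
\begin{itemize}
\item[\em (a)] Let $m\ge40$. If $S$ is $m$-flat and $(Km,m/8)$-balanced, then it is $(\lceil m/3\rceil,1-\epsilon_0)$-screened, where $\epsilon_0=\epsilon_0(K,d,\alpha)>0$.
\item[\em (b)] Let $v\ge1$. Suppose that for each $x$ the cube $\{y:|y-(x,a+w)|_\infty<w\}$ contains at most $v$ blue sites. Then $S$ is $(a+w,p)$-screened with
\[ p=Cw^{d+1}\exp\big(-c(w^d/v)^{1/(d-1)}\big), \]
and with $p=0$ if $v<w-1$.
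\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix $x$ and let $a=\lceil m/3\rceil$. Column $x'$ has at least $\lfloor m/4\rfloor-h(x')$ red sites with $-m<z\le m/4$. Averaging against $P_{Km}(x'-x)$, we find a level $b$ in this range with
\[ \sum_{x':\,(x',b)\notin S}P_{Km}(x'-x)\ge1/20. \]
Let $\Pi(y)$ be the probability that a walk from $y$ first reaches level $a$ at $(x,a)$. Its values on the bottom level sum to one, and they are comparable by reflection and the Harnack inequality. So $\Pi(x',z)\ge cP_{a-z}(x'-x)$ on the bottom level and on level $a$. By the maximum principle the same holds in between. Since $m/12\le a-b\le2m$, a Harnack chain gives $P_{a-b}\ge c_KP_{Km}$. Thus with probability at least $c_K'/N$ the walk first reaches level $b$ at a red site and first reaches level $a$ at $(x,a)$. The latter event alone has probability $1/N$.

(b) The walk enters the cube by the time it reaches level $a+w$ with probability at most $Cw^{d+1}/N$. It must then travel through blue sites to the center, which is impossible if $v<w-1$. Otherwise let $r=\lceil C_*(v/w)^{1/(d-1)}\rceil$, with $C_*$ a large constant. We may assume $w>2r+1$, since the bound is trivial otherwise. The cube contains at least $cw/r$ concentric shells of thickness $2r+1$, and half of them have at most $Cvr/w\le CC_*^{1-d}r^d$ blue sites. From the middle of such a shell, the walk stays inside it for $\lfloor cr^2\rfloor$ steps with probability at least $\frac12$. At the end of these steps it is at a blue site of the shell with probability at most $CC_*^{1-d}\le\frac14$. So it passes each such shell with conditional probability at most $\frac34$.
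\end{proof}

\section{Discrepancies and sprinkling}\label{s:coupling}

Drive two configurations $S,S'$ by the same walks. Call the sites of $S'\setminus S$ positive {\bf discrepancies}, and those of $S\setminus S'$ negative ones. A particle moves in both systems until it stops in both or meets a discrepancy. In the second case it stops in one system, after which the two colors of that site agree. It continues in the other system, and we say that it has picked up the discrepancy and carries it. It passes over discrepancies of the same sign. Where it stops, it either deposits the discrepancy, or meets one of the opposite sign and both disappear. Thus discrepancies are never created, inclusion is preserved, and each discrepancy follows a simple random walk with pauses.

We also use dynamics with a {\bf floor} at level $a$ and a {\bf ceiling} at level $b$. The states satisfy $\{z\le a\}\subset S\subset\{z\le b\}$. A red particle that stops at level $a$, or a blue one that stops at level $b+1$, changes nothing. The description above still holds, except that a discrepancy disappears if its carrier stops at one of these two levels. Let $\Bl$ and $\Rd$ be the Markov operators for one blue and one red particle. Put $\Bl_p=(1-p)I+p\Bl$ and $\Rd_p=(1-p)I+p\Rd$. A function $f$ is {\bf $\iota$-increasing} if $0\le f(S\cup\{y\})-f(S)\le\iota$ for all $S$ and $y$. By the coupling, all these operators preserve that property.

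The next lemma bounds an exponential moment by an expectation for a process that is slightly more blue.

\begin{lemma}\label{sprinkle}
Let $f$ be $\iota$-increasing and $\lambda>0$.
\begin{itemize}
\item[\em (a)] If $\iota=1$, $q=(1-e^{-\lambda})/\lambda$ and $\beta=pe^\lambda\le1$, then
$\Bl_pe^{\lambda f}\le e^{\lambda\Bl_{\beta q}f}$ and $\Rd e^{\lambda f}\le e^{\lambda\Rd_qf}$.
\item[\em (b)] If $\epsilon=\lambda\iota\le1$, then
$\Bl e^{\lambda f}\le e^{\lambda\Bl\Bl_\epsilon f}$ and $\Rd e^{\lambda f}\le e^{\lambda\Rd_{1-\epsilon}f}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply $e^{\pm\lambda u}\le1+(e^{\pm\lambda}-1)u$, valid for $u\in[0,1]$, to the absolute change of $f$. Then use $1+s\le e^s$.

For (b), let $\xi$ be the value of $f$ after the particle stops. It lies in an interval of length $\iota$, so $\log\EE e^{\lambda\xi}\le\lambda\EE\xi+\lambda^2\operatorname{Var}\xi$. For a red particle, $\operatorname{Var}\xi\le\EE(f-\xi)^2\le\iota(f-\Rd f)$. For a blue particle, let $\xi'$ come from an independent walk, and let $\xi''$ be the value of $f$ after releasing both walks in succession, starting with the one that defines $\xi'$. Then $\xi''\ge\max(\xi,\xi')$, so
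\[ \operatorname{Var}\xi=\EE(\xi-\xi')_+^2\le\iota\,\EE(\xi''-\xi')=\iota(\Bl^2f-\Bl f).\qedhere \]
\end{proof}

\begin{lemma}\label{behind}
Let $|a|\le m$, $0<\lambda\le n$, $\beta=pe^\lambda<1$ and $T_0=n^{3d}$. For $Q\subset\T$, let $F(S)$ count the blue sites of $Q\times\{z>a\}$. For every $s>0$, with probability at most $e^{-\lambda s}$ the chain is $m$-flat on $[0,T_0]$, is $(a,p)$-screened at all integer times in this interval, and satisfies
\[ F(S_{T_0})>\frac{\beta|Q|+1/2}{1-\beta}+s. \]
\end{lemma}

\begin{proof}
Suppose $S_t$ is screened. Given the site where the blue walk first reaches level $a$, the probability that it has met no red site earlier is at most $p$. We can therefore mark the walk with probability $p$, independently of its path from that site onward, so that every walk that has met no red site is marked. If $S_t$ is not screened, mark the walk independently.

Let $\hat S$ have floor $a$ and ceiling $m$, start from $\{z\le m\}$, and use all red walks but only the marked blue ones. It is a Markov chain that alternates $\Bl_p$ and $\Rd$. It contains $S_t$ as long as the latter stays flat and screened. By Lemma~\ref{sprinkle}(a) and backward induction,
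\[ \log\EE e^{\lambda F(\hat S_{T_0})}\le\lambda\EE F(\tilde S_{T_0}), \]
where $\tilde S$ has the same initial state and alternates $\Bl_{\beta q}$ and $\Rd_q$.

Let $N\mu_t$ be the expected number of sites of $\tilde S_t$ above level $a$. By translation invariance $\EE F(\tilde S_t)=|Q|\mu_t$. Since the initial state is maximal, $\mu_t$ is nonincreasing along integer times. The sum $\sum_{y\in\tilde S_t}(z(y)-a)_+$ is nonnegative and starts below $4m^2N$. By Lemma~\ref{hit}(a), its expected increment in one step is at most $q(\beta(\mu_t+1)-\mu_t)$. Summing over $t$ and using $q\ge1/(1+\lambda)$, we get
\[ (1-\beta)\mu_{T_0}\le\beta+\frac{4m^2N}{qT_0}\le\beta+\frac1{2N}. \]
Markov's inequality finishes the proof.
\end{proof}

In the remaining two lemmas of this section, $m\le CL$.

\begin{lemma}\label{influence}
Let $\rho=\lceil L^{12}\rceil$, and let $F(S)$ be the mean of $h$ over a cube $Q\subset\T$ of side $\rho$. Take floor $-m$ and ceiling $m$. Any product of $j\le n^dL^3$ operators from $\{\Bl,\Rd\}$ maps $F$ to an $\iota_j$-increasing function, where
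\[ \iota_j=\frac{L^9}{\rho\,(1+j/N)}. \]
\end{lemma}

\begin{proof}
We must bound $\rho^{1-d}$ times the probability that a single discrepancy is alive and lies over $Q$ after $j$ particles. The bound is trivial for $j<2NL^6$, so assume $j\ge2NL^6$.

We first show that the discrepancy cannot stall. Suppose that it rests at $y=(x_0,z_0)$, and define
\[ \theta(x,z)=\operatorname{sign}(z_0-z)\,P_{|z-z_0|}(x-x_0). \]
Then $\Delta\theta$ is $1$ at the site above $y$, is $-1$ at the site below $y$, and vanishes elsewhere except on the two end levels. On each end level it has sum zero and $\ell^1$ norm $O(1/n)$. Let $J$ be the sum of $\theta$ over the blue sites above the floor. It ranges over an interval of length at most $2m$.

Stop each particle when it visits $y$, where $\theta=0$. A blue particle starts where $\theta$ has mean $1/N$. Its expected number of steps from the site below $y$, divided by $2d$, is at most the probability that it visits $y$. Its expected number of steps from each bottom site equals a common value up to $O(m/N)$, by comparison with the walks stopped at levels $-m$ and $m+1$. So by Dynkin's formula, the mean of $\theta$ at its final position is at least
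\[ \frac1N-\PP(\text{it visits }y)-\frac{Cm}{nN}. \]
The same bound holds for a red particle and $-\theta$. The floor and ceiling only increase $J$, because $\theta\ge0$ on the floor and $\theta\le0$ above the ceiling. Thus each particle increases $J$ in mean by at least $1/2N-\PP(\text{it visits }y)$. By optional stopping, the expected number of particles until $y$ is visited is at most $CmN$, for any state and any sequence of colors. Hence, with probability $1-e^{-cL^2}$, the discrepancy is picked up in every block of $\lceil NL^3\rceil$ particles during which it is alive.

Let $\omega$ be the path of the discrepancy, extended to an infinite simple random walk, and let $\tau$ be the number of steps it has made after $j$ particles. Each particle picks it up with probability at most $Cm/N$, and then carries it for at most $Cmn$ steps on average. So $\EE\tau\le Cm^2nj/N$.

Put $j_1=\min(n^2,\lfloor j/2NL^6\rfloor^2)$. From any starting point, $\omega$ visits $\{|z|\le m\}$ at most $Cm\sqrt{j_1}$ times on average in its first $j_1$ steps. So it makes at most $L^3\sqrt{j_1}$ such visits with probability $1-e^{-cL^2}$. Different pickups occur at different visits. Therefore, except with probability $e^{-cL^2}$, a surviving discrepancy has $\tau\ge j_1$.

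Let $y_0\in Q\times\{0\}$ and $\Gamma=G(\cdot,y_0)+Cn^{2-d}$. By \eqref{green} we can choose $C$ so that $\Gamma\ge0$ everywhere and $\Gamma\ge c\rho^{2-d}$ on $Q\times[-m,m]$. Since $\Delta\Gamma\le1/|V|$, optional stopping and \eqref{green} give
\[ \EE[\Gamma(\omega_\tau);\tau\ge j_1]\le\EE\Gamma(\omega_{j_1})+\frac{\EE\tau}{|V|}\le Cj_1^{1-d/2}+CL^5n^{2-d}\le\frac{CL^8}{1+j/N}. \]
The last step uses $d\ge3$ and $j/N\le nL^3$. The required probability is thus at most $C\rho^{d-2}L^8/(1+j/N)+e^{-cL^2}$.
\end{proof}

\begin{lemma}\label{order}
Let $S_t,S_t'$ be competitive erosion chains driven by the same walks, with no floor or ceiling and not necessarily stationary. Suppose that $|\bar h|\le1$ and $\bar h'=3$ at time $0$. Put $T_1=\lfloor n^dL^3/4\rfloor$. Then with probability at most $e^{-cL^2}$ both chains are $m$-flat on $[0,T_1]$ and $S_{T_1}\not\subset S'_{T_1}$.
\end{lemma}

\begin{proof}
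Let $\nu$ be the uniform distribution on the bottom level, and put
\[ \Gamma(y,y')=G(y,y')-G\nu(y)-G\nu(y'). \]
This kernel is symmetric, and $\Delta_y\Gamma(y,y')=\nu(y)-\one_{y=y'}$. By \eqref{green} the sum of $|\Gamma(\cdot,y')|$ over any level is at most $Cn$. Tag a negative discrepancy and call its position $Z$. Let
\[ J=\sum_i\operatorname{sign}(i)\,\Gamma(Z_i,Z), \]
where the sum is over the other discrepancies $i$, with positions $Z_i$.

Follow the particles one step at a time until the tagged discrepancy disappears. No positive discrepancy makes a step from $Z$, and the tagged one makes no step from the site of a positive one, since the two would have been annihilated. So a step of discrepancy $i$ from $y$ increases $J$ in mean by at least $\operatorname{sign}(i)\nu(y)/2d$. A step of the tagged discrepancy does not decrease $J$ in mean, because $\sum_i\operatorname{sign}(i)>0$, so the same bound holds for it. The annihilation of another pair does not change $J$.

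While the chains are flat, only blue particles visit the bottom level. The expected number of steps that a blue particle makes from this level is $2d(\EE z(X)-z_{\rm bottom})$. It carries a positive discrepancy exactly when it moves in $S'$ alone, and a negative one exactly when it moves in $S$ alone. Thus a blue particle increases $J$ in mean by at least $\EE[z(X')-z(X)]/N$, and a red particle by at least $0$.

Let $\tau\le T_1$ be the first time at which the tagged discrepancy has disappeared, or flatness has failed, or $T_1$ is reached. Up to time $\tau$, the difference $\sum z(X')-\sum z(Y')$ is the change in the total height of $S'$, which is $O(m^2N)$. By Lemma~\ref{hit}(a), the conditional means of $z(Y')$ and $z(X)$ are at least $3$ and at most $2$, respectively. Since $|J|\le Cmn$ at times $0$ and $\tau$,
\[ Cmn\ge\EE[J_\tau-J_0]\ge(\EE\tau-Cm^2N)/N. \]
So $\EE\tau\le Cn^dL$, whatever the flat initial states. By the Markov property, the tagged discrepancy survives $T_1$ flat steps with probability at most $2^{-cL^2}$. Sum over the initial negative discrepancies.
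\end{proof}

\section{Proofs of main lemmas}\label{s:proofs}

\begin{proof}[Proof of Lemma \ref{macro}]
Let $S^*$ consist of $k$ lowest sites, so that $\{z<a\}\subset S^*\subset\{z\le a\}$ for some $a\in\{0,1\}$. Put $\eta=\one_S-\one_{S^*}$, solve $-\Delta v=\eta$, and define
\[ \Psi=\mathcal E(v)^{1/2}=\sup\{\ip{\eta}{\theta}:\mathcal E(\theta)\le1\}. \]
In one step $\Psi^2$ changes by $2(v(X)-v(Y))$ plus the effective resistance between $X$ and $Y$. The triangle inequality shows that $\Psi$ changes by at most $C$.

Let $u$ and $u'$ be the expected numbers of visits of the blue and the red particle before they stop, divided by $2d$. Then
\[ \EE(\one_X-\one_Y)=-\Delta\big((a-z)/N-u+u'\big). \]
The function $u\ge0$ is supported on $S$, where $\eta\ge0$. The function $u'\ge0$ is supported off $S$, where $\eta\le0$. Hence
\[ \EE[v(X)-v(Y)]\le\ip{\eta}{a-z}/N=-W/N,\qquad W=\sum_{S\triangle S^*}|z-a|. \]

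Let $j(x)$ be the number of sites of $S\triangle S^*$ in column $x$. Then $\sum_xj(x)^2\le4W+N$. If $\theta$ has mean zero, the Cauchy--Schwarz inequality in each column and the Poincar\'e inequality give
\[ \sum_x\max_z\theta(x,z)^2\le\frac2n\sum_V\theta^2+2n\mathcal E(\theta)\le Cn\mathcal E(\theta). \]
Therefore $\Psi^2\le Cn(W+N)$, and the drift of $\Psi^2$ is at most $C-c\Psi^2/n^d$. By concavity the drift of $\Psi$ is at most $C/\Psi-c\Psi/n^d$. Let $\lambda=n^{-d/2}$. Treating large and bounded values of $\lambda\Psi$ separately, we get
\[ \EE[e^{\lambda\Psi_1}\mid S_0]\le(1-\lambda^2)e^{\lambda\Psi_0}+C. \]
By stationarity $\EE e^{\lambda\Psi}\le Cn^d$, so it is likely that $\Psi\le Cn^{d/2}L$.

For $R\in[\delta n,n]$, the function $\theta(x,z)=P_R(x-x_0)$ has energy at most $Cn^{-d}$, and $\ip{\eta}{\theta}$ differs from $\ip{P_R(\cdot-x_0)}{h}$ by at most one. This gives the balance.

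Next let $w=\lfloor\delta n/4\rfloor$ and $\theta=\min(1,(z-1)_+/w)$, which has energy at most $Cn^{d-2}$. It follows that at most $Cn^{d-1}L$ blue sites lie above level $w+1$. By Lemma~\ref{screen}(b), $S_0$ is then $(2w+1,e^{-n^c})$-screened. So the probability that $z(X_0)>2w$ is smaller than any prescribed power of $1/n$. By stationarity it equals the probability that $z(Y_0)>2w$. If there is a blue site above level $2w$, then with probability at least $1/N$ the red particle first reaches the highest level containing a blue site at a blue site. Hence it is likely that there is no blue site above level $2w$. Flatness follows by symmetry.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descend}]
Take $K\ge16$ and $\delta\le\alpha/8$. Fix $x_0$, which we translate to $0$, and a sign $\sigma$. Put $\rho_t=R-2t/N$ and $\eta_t=\one_{S_t}-\one_{z\le0}$. With $\varphi_\rho$ as in Lemma~\ref{hit}, let
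\[ J_t=\ip{\eta_t}{\varphi_{\rho_t}}, \]
stopped when $S_t$ is no longer $m$-flat. Writing $\rho=\rho_{t+1}$, we have
\[ J_{t+1}-J_t=\ip{\eta_t}{\varphi_\rho-\varphi_{\rho_t}}+\varphi_\rho(X_t)-\varphi_\rho(Y_t). \]
By \eqref{taylor}, the first term is $2\sigma\ip{D_\rho}{h_t}/N+O(e_\rho/N)$. Apply Lemma~\ref{hit}(c) to $S_t$ and to the $(m+1)$-flat set $S_{t+1/2}$. Since $h_{t+1/2}\ge h_t$ and $\psi+\sigma D_\rho\ge0$, the other two terms together have conditional mean at most $-2\sigma\ip{D_\rho}{h_t}/N+Ce_\rho/N$. The main terms cancel. The total drift of $J$ is therefore at most
\[ \frac CN\sum_{t=1}^\tau e_{\rho_t}\le C(\log R+m/K+\delta m), \]
where $C$ depends only on $d$ and $\alpha$.

For $|z|\le m+1$ we have $|\varphi_\rho|\le CP_\rho\le C\rho^{1-d}$. So the martingale part of $J$ has increments at most $C/m$. By Lemma~\ref{hit}(b) its conditional variances sum to at most $CN^{-1}\sum_t\rho_t^{1-d}\le C$; this uses $d\ge3$. Freedman's inequality \cite{Fr} states that a martingale with increments bounded by $b$ and total conditional variance at most $v$ rises by $s$ with probability at most $e^{-s^2/(2v+2bs)}$. Hence the martingale part exceeds $m/100$ with probability at most $e^{-cm^2}$.

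While the chain is flat, $J_t=\sigma\ip{P_{\rho_t}}{h_t}+O(m/K)$. On the event in the lemma, and outside this exceptional event, we thus have
\[ \sigma\ip{P_{Km}}{h_\tau}\le\frac m{20}+\frac m{100}+C(\log R+m/K+\delta m)\le\frac m{10}, \]
provided $K$ and $C_0$ are large and $\delta$ is small. Take a union bound over $x_0$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{holes}]
We alternate Lemmas~\ref{behind} and~\ref{screen}(b). Each round gives a property that holds at all integer times up to $T$, starting $T_0$ steps later than in the previous round. There are fewer than $L$ rounds, and in each we take a union bound over times and over the cubes $Q\subset\T$ of side $2m+1$. Say that $S$ is \emph{$(a,v)$-sparse} if every such cube has at most $v$ blue sites above level $a$.

By Lemma~\ref{screen}(a), the chain is $(a_0,1-\epsilon_0)$-screened with $a_0=\lceil m/3\rceil$. Apply Lemma~\ref{behind} with $\lambda=\epsilon_0/2$ and $s=CL$. Since $L\le m^2\le m^{d-1}$, it is likely that the chain is $(a_0,Cm^{d-1})$-sparse. Lemma~\ref{screen}(b) with $w_0=\lceil m^{1-1/(2d)}\rceil$ then shows that it is $(a_0+w_0,e^{-2\lambda})$-screened with $\lambda=m^{1/(2d)}$.

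Suppose now that the chain is $(a,e^{-2\lambda})$-screened, with $m^{1/(2d)}\le\lambda\le n$. By Lemma~\ref{behind} with $\beta=e^{-\lambda}$, it is likely to be $(a,v)$-sparse with $v=2+CL/\lambda$. If $\lambda<\sqrt L$, apply Lemma~\ref{screen}(b) with
\[ w=\lceil C'L^{1/d}\lambda^{(d-2)/d}\rceil. \]
For large $C'$ we have $c(w^d/v)^{1/(d-1)}\ge5\lambda$, while $Cw^{d+1}\le e^\lambda$. So the chain is $(a+w,e^{-4\lambda})$-screened, and $\lambda$ has doubled. Repeat until $\lambda\ge\sqrt L$. As $d\ge3$, the widths $w$ grow geometrically, and their sum is at most
\[ CL^{1/d}L^{(d-2)/(2d)}=C\sqrt L. \]

At this point $v\le C\sqrt L$. Lemma~\ref{screen}(b) with $w=\lceil v\rceil+2$ shows that the chain is $(a,0)$-screened for some $a\le a_0+w_0+C\sqrt L$. A last application of Lemma~\ref{behind}, with $p=0$, $\lambda=CL$ and $s=\frac14$, shows that it is likely that $S_T$ has no site above level $a$. If $C_1$ is large, then $a\le m/2-1$, and all the levels and widths used above are at most $m$.
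\end{proof}

\begin{proof}[Proof of Lemma \ref{polylog}]
Let $S'$ start from $\{z\le3\}$ and use the same walks as the stationary chain $S$. By \eqref{apriori}, with $\alpha/2$ in place of $\alpha$, there is an integer $m_1\le CL$ such that stationary chains are likely to be $m_1$-flat about their own zero levels on $[0,T_1]$. Drive two further stationary chains, with $k\pm(m_1+4)N$ blue sites, by the same walks. It is likely that they enclose $S'$ at time $0$, and then they do so at all times. So with $m=2m_1+5$, it is likely that $S$ and $S'$ are both $m$-flat on $[0,T_1]$. By Lemma~\ref{order} it is also likely that $S_{T_1}\subset S'_{T_1}$.

Let $\hat S$ be the version of $S'$ with floor $-m$ and ceiling $m$. The two agree as long as $S'$ is $m$-flat. Take $\rho,Q,F$ and $\iota_j$ as in Lemma~\ref{influence}, and put $\lambda=CL$ and $\epsilon_t=\lambda\iota_{T_1-1-t}\le1$. Define $\tilde S$ by modifying step $t$ of $\hat S$ in two ways: add a second blue particle with probability $\epsilon_t$, and independently omit the red particle with probability $\epsilon_t$.

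After either half of step $t$, between $T_1-1-t$ and $3T_1$ particles remain to be released. By Lemma~\ref{influence}, the conditional mean of $F(\tilde S_{T_1})$ is then an $\iota_{T_1-1-t}$-increasing function of the current state. Lemma~\ref{sprinkle}(b) and backward induction give
\begin{equation}\label{mgf}
\log\EE e^{\lambda F(\hat S_{T_1})}\le\lambda\,\EE F(\tilde S_{T_1}).
\end{equation}

The law of $\tilde S_{T_1}$ is invariant under horizontal translations, so $\EE F(\tilde S_{T_1})$ is its expected mean height. The mean height starts at $3$. The expected number of modifications is
\[ 2\sum_t\epsilon_t\le CNL^{11}/\rho\le N, \]
so they contribute at most $1$. The only other way to gain blue sites is for a red particle to stop on the floor. Since $\tilde S\supset\hat S$, such a particle would also stop on the floor in $\hat S$, and then $S'$ would fail to be $m$-flat. This event has probability less than $1/(2m)$, so it contributes at most $1$. Hence $\EE F(\tilde S_{T_1})\le5$.

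By \eqref{mgf} it is likely that $F(\hat S_{T_1})\le6$, and therefore that $F(S_{T_1})\le6$. By stationarity, symmetry and a union bound, it is likely that the mean of $h_0$ over every cube of side $\rho$ lies in $[-7,7]$. Finally, for $R\ge L^{14}$ the kernel $P_R$ differs from its convolution with the uniform distribution on such a cube by $O(\rho/R)$ in $\ell^1$. Since $|h_0|\le m$, the set $S_0$ is $(R,7+Cm\rho/R)$-balanced, and $Cm\rho/R\le1$.
\end{proof}

\end{document}
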